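\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Holomorphic Group Actions without Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every integer $m>1$ which is not a prime power there is a holomorphic automorphism of $\bbC^7$ of order $m$ with no fixed point. More generally, we prove that a complex reductive group acts holomorphically on some $\bbC^n$ without fixed points if and only if it is not an extension of a finite $p$--group by a torus. As an application we characterize the finite groups that act freely and holomorphically on the product of $\bbC^n$ with an affine quadric.
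\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a homeomorphism of Euclidean space of finite order $m>1$. If $m$ is a prime power, then Smith theory provides a fixed point. For all other $m$ there are examples without one; they go back to Conner and Floyd \cite{CF} and Kister \cite{Ki}, and smooth examples exist on $\bbR^7$ \cite{HKMS}. By contrast, a polynomial automorphism of $\bbC^n$ of finite order always has a fixed point (see \cite{PR}, \cite{Kr}).

The holomorphic case lies between these two. The \emph{holomorphic fixed point problem} asks whether a finite group, or more generally a complex reductive group, must fix a point when it acts holomorphically on $\bbC^n$. This is the weakest form of the linearization problem (see \cite{Hu}, \cite{Ku2}). Derksen and Kutzschebauch \cite{DK} constructed actions that cannot be linearized, but their actions have fixed points, and to our knowledge no example without fixed points has been found for any reductive group. We settle the problem as follows.

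\begin{theorem}\label{thm-cyclic}
If $m>1$ is not a prime power, then $\bbC^7$ has a holomorphic automorphism of order $m$ without fixed points.
\end{theorem}

This comes from a general method for turning maps between linear spheres into holomorphic actions. Let $K$ be a compact Lie group, $V$ a real orthogonal representation of $K$, and $S(V)$ its unit sphere.

\begin{definition}
The linear sphere $S(V)$ is \emph{compressible} if $\dim V\ge2$ and there is a $K$--map $S(V)\to S(V)$ of degree zero.
\end{definition}

\begin{theorem}\label{thm-main}
If $S(V)$ is compressible and $d=\dim V$, then $K$ acts on $\bbC^{2d-1}$ by holomorphic automorphisms in such a way that a closed subgroup has a fixed point in $\bbC^{2d-1}$ if and only if it has one in $S(V)$.
\end{theorem}

It follows that Smith theory is the only source of fixed points.

\begin{theorem}\label{thm-reductive}
Let $G$ be a complex reductive group with identity component $G^\circ$. Every holomorphic action of $G$ on every $\bbC^n$ has a fixed point if and only if $G^\circ$ is a torus and $G/G^\circ$ is a $p$--group for some prime $p$.
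\end{theorem}

\begin{corollary}\label{cor-isotropy}
Every finite group acts holomorphically on some $\bbC^n$ with all isotropy subgroups of prime power order.
\end{corollary}

Adem and Smith \cite{AS} proved that a countable group acts freely and properly on some $\bbR^n\times\bbS^m$ exactly when its cohomology is periodic. They also showed that an action of a finite group with periodic isotropy can be made free by multiplying with a homotopy sphere. The complex counterpart of $\bbS^m$ is the affine quadric
\[
Q^m=\{z\in\bbC^{m+1}: z_0^2+\dots+z_m^2=1\},
\]
and Corollary~\ref{cor-isotropy} allows us to carry these statements, for finite groups, into the holomorphic category.

\begin{theorem}\label{thm-free}
Let a finite group $G$ act holomorphically on a Stein manifold $X$, and suppose that all isotropy subgroups have periodic cohomology. Then for some $n,m>0$ there is a free holomorphic action of $G$ on $X\times\bbC^n\times Q^m$ for which the projection to $X$ is equivariant.
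\end{theorem}

\begin{corollary}\label{cor-free}
A finite group acts freely and holomorphically on some $\bbC^n\times Q^m$, $m>0$, if and only if it has periodic cohomology.
\end{corollary}

In \cite{AS}, spheres with suitable Euler classes are found one prime at a time and combined by joins. Obstructions of finite order are then removed by further joins, until one has an equivariant fibration that becomes a product when the group is forgotten. The assembly in Section 2 is similar, with the opposite local requirement: the Euler class is to vanish at $p$, instead of being effective there. The step that removes obstructions by joins is used in Section 5.

The existence of the compressible spheres of Section 2 is known from the work of Conner and Floyd \cite{CF}, Conner and Montgomery \cite{CM}, the Hsiangs \cite{HH}, Oliver \cite{O} and Bartsch \cite{Ba}; we include a proof. The idea of forming the telescope of a map of degree zero is due to Conner and Floyd. What is new is Section 3, where the telescope is built from holomorphic embeddings and identified with $\bbC^n$. For this we use equivariant Oka theory \cite{HK}, \cite{KLS} and the Anders\'en--Lempert theorem \cite{AL}. The use of the latter to recognize an increasing union as $\bbC^n$ follows Wold \cite{W}.

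\section{Joins of Linear Spheres}

In this section $K$ is a compact Lie group, $T$ is a maximal torus and $N(T)$ is its normalizer. For a closed subgroup $H\supset T$ we put
\[
i(H)=[N(T):N(T)\cap H].
\]
Since the maximal tori of $H$ are conjugate in $H$, the group $N(T)$ acts transitively on $(K/H)^T$. Thus this set has $i(H)$ elements. If $K$ is finite, then $T=1$ and $i(H)$ is the index of $H$.

\begin{lemma}\label{lem-torus}
If $\dim V^T\ge2$, then a $K$--map $f\colon S(V)\to S(V)$ has the same degree as its restriction $f^T$ to $S(V^T)$.
\end{lemma}

\begin{proof}
The cone on $f$ multiplies the Thom class of $V$ in $T$--equivariant rational cohomology by $\deg f$. This class restricts to the Thom class of $V^T$ times the Euler class of $V/V^T$. The Euler class is a product of nonzero weights, so the restriction is nonzero, and the cone on $f^T$ multiplies it by $\deg f^T$.
\end{proof}

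\begin{lemma}\label{lem-degree}
Let $x\in S(V)$ have isotropy subgroup $H\supset T$, with $\dim V^H\ge2$. Given a $K$--map $f_0\colon S(V)\to S(V)$ and an integer $c$, there is a $K$--map $f$ which agrees with $f_0$ outside a prescribed invariant neighborhood of the orbit $Kx$ and satisfies
\[
\deg f=\deg f_0+c\cdot i(H).
\]
\end{lemma}

\begin{proof}
Write $x^\perp=\tau\oplus\nu$, where $\tau$ is tangent to the orbit. As $(K/H)^T$ is finite, $\tau^T=0$. Therefore $\nu^T=(x^\perp)^T$ and $\nu^H\ne0$. Let $y=f_0(x)\in V^H$. After an equivariant homotopy supported near the orbit, we may assume that on a small tube $K\times_HD(\nu)$ we have $f_0[k,u]=ky$.

Consider the $H$--map
\[
\theta\colon D(\nu)/S(\nu)=S^\nu\longrightarrow S^\nu\subset S^{x^\perp}\cong S(V)\longrightarrow S(V).
\]
The first arrow is a suspension of a based map of degree $\pm c$ on the circle given by a line in $\nu^H$. The homeomorphism is stereographic projection, with $\infty$ going to $x$. The last arrow is an isometry which carries $x$ to $y$ and is the identity on $(V^H)^\perp$. Thus $\theta$ sends the base point to $y$. We choose the sign so that $\theta$ has degree $c$ on $T$--fixed sets, where $D(\nu^T)$ is oriented as a subset of $S(V^T)$.

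Set $f[k,u]=k\theta(u)$ on the tube and $f=f_0$ elsewhere. The tube meets $S(V^T)$ in $i(H)$ discs, which $N(T)$ permutes transitively. An element of $N(T)$ affects the orientations of source and target in the same way, so each disc adds $c$ to the degree on $S(V^T)$. Now apply Lemma~\ref{lem-torus}.
\end{proof}

Recall that the join $S(V)*S(V')$ is the linear sphere $S(V\oplus V')$.

\begin{proposition}\label{prop-join}
Suppose that for $j=1,\dots,k$ we are given a point of a linear sphere $S(V_j)$ whose isotropy subgroup $H_j$ contains $T$ and satisfies $\dim V_j^{H_j}\ge2$. If the integers $i(H_j)$ have no common prime factor, then $S(V_1)*\dots*S(V_k)$ is compressible.
\end{proposition}

\begin{proof}
The given points lie in the join and have the same isotropy subgroups there. Choose integers $c_j$ with $1+\sum c_j\,i(H_j)=0$. Starting from the identity map, apply Lemma~\ref{lem-degree} at each of the points in turn.
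\end{proof}

The group $K$ is called \emph{$p$--toral} if its identity component is a torus and its group of components is a $p$--group. Trivial groups are allowed in both roles.

\begin{proposition}\label{prop-exist}
If $K$ is not $p$--toral for any prime $p$, then it has a compressible linear sphere without fixed points.
\end{proposition}

\begin{proof}
The finite group $N(T)/T$ is nontrivial, since otherwise $K=T$. For each prime $p$ dividing its order, let $N_p\subset N(T)$ be the preimage of a Sylow $p$--subgroup. This is a $p$--toral group, so $N_p\ne K$. By the Peter--Weyl theorem, the real functions on $K/N_p$ contain a nontrivial irreducible representation $U_p$, and $U_p$ has a unit vector $x_p$ fixed by $N_p$.

Let $H_p$ be the isotropy subgroup of $x_p$. Then $i(H_p)$ divides $|N(T)/T|$ and is prime to $p$, so these integers have no common prime factor. Proposition~\ref{prop-join} applies to the representations $V_p=U_p\oplus U_p$, none of which has a nonzero $K$--fixed vector.
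\end{proof}

\section{Telescopes of Quadrics}

In this section we prove Theorem~\ref{thm-main}. We begin with the results from complex analysis that will be needed. The first is a special case of the main theorem of \cite{KLS}, which extends \cite{HK}.

\begin{theorem}\label{thm-equiv-oka}
Let $K$ be a compact Lie group and $X$ a Stein manifold with a holomorphic action of the complexification $K^{\bbC}$. Let a complex Lie group $\mathcal H$ act holomorphically and transitively on a manifold $Z$, and let $K^{\bbC}$ act on $Z$ through a holomorphic homomorphism to $\mathcal H$. Then every continuous $K$--map $X\to Z$ is $K$--homotopic to a holomorphic one.
\end{theorem}

The second is the Oka--Grauert principle (see \cite{Gr} and \cite{F2}, Chapter 5).

\begin{theorem}\label{thm-grauert}
Every continuous section of a holomorphic principal bundle over a Stein manifold is homotopic to a holomorphic section. If $U\subset\bbC^d$ is a Stein Runge domain, then every null--homotopic holomorphic map from $U$ to a complex Lie group is a locally uniform limit of holomorphic maps defined on all of $\bbC^d$.
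\end{theorem}

The third is due to Anders\'en and Lempert (\cite{AL}, Theorem 2.1). We write $B(r)$ for the open ball of radius $r$ about the origin of $\bbC^N$.

\begin{theorem}\label{thm-AL}
Let $N\ge2$. An injective holomorphic map $B(r)\to\bbC^N$ whose image is a Runge domain is a locally uniform limit of holomorphic automorphisms of $\bbC^N$.
\end{theorem}

Now fix a representation $V$ of dimension $d\ge2$ and a $K$--map $f_0\colon S(V)\to S(V)$ of degree zero. Let $W=V\otimes\bbC$. We write $z\cdot w$ for the complex bilinear extension of the inner product and $|z|$ for the Hermitian norm. All square roots below are principal values. Put
\[
Q=\{q\in W:q\cdot q=1\},\qquad Y=Q\times W,\qquad N=\dim Y=2d-1 .
\]
For $R>1$ let $L(R)$ be the compact invariant set of points $(q,v)\in Y$ with $|q|\le R$ and $|v|\le R$.

A point $q=x+iy$ lies in $Q$ exactly when $x\perp y$ and $|x|^2=1+|y|^2$. By shrinking $y$ and $v$ to zero and rescaling $x$, we obtain equivariant deformation retractions of $Q$, of $Y$ and of the interior of $L(R)$ onto $S(V)$. The complex orthogonal group of $W$ is transitive on $Q$. Hence Theorem~\ref{thm-equiv-oka} gives a holomorphic $K$--map
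\[
f\colon Q\to Q
\]
which corresponds to $f_0$ under this retraction, up to $K$--homotopy. When the group is forgotten, $f$ is null--homotopic.

We use this null--homotopy to introduce coordinates, which will not be equivariant. Fix $e\in S(V)$, let $E=\{b\in W:b\cdot e=0\}$, and let $\pi\colon W\to E$ be the projection along $e$. We identify $E\times W$ with $\bbC^N$. The set
\[
U=\{z\in W:|z\cdot z-1|<1\}
\]
is a polynomial polyhedron, so $U$ and $E\times U$ are Stein Runge domains.

\begin{lemma}\label{lem-frame}
There is a holomorphic map $A\colon U\to SO(W)$ with
\[
A(z)e=f\bigl(z/\sqrt{z\cdot z}\,\bigr),
\]
which is a locally uniform limit of holomorphic maps $A_k\colon W\to SO(W)$.
\end{lemma}

\begin{proof}
The right hand side is a null--homotopic map $U\to Q$. It therefore has a null--homotopic continuous lift to the principal bundle $SO(W)\to Q$, $g\mapsto ge$. By Theorem~\ref{thm-grauert} this lift is homotopic to a holomorphic lift, and the latter can be approximated as claimed.
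\end{proof}

For $(q,v)\in Y$ define
\[
s=v\cdot f(q),\qquad a=v-sf(q),
\]
so that $a\cdot f(q)=0$. For $\delta>0$ let $D_\delta\subset Y$ be the open set where $|\delta s|<1$, and define
\[
\Theta_\delta\colon D_\delta\to E\times U,\qquad
\Theta_\delta(q,v)=\bigl(A(z)^{-1}a,\ z\bigr),\quad\text{where } z=\sqrt{1+\delta s}\;q .
\]
This map is biholomorphic. Its inverse sends $(b,z)$ to $(q,v)$, where
\[
q=z/\sqrt{z\cdot z},\qquad v=A(z)b+\delta^{-1}(z\cdot z-1)f(q).
\]

Next let $\e>0$ and let $P$ be one of the maps $A$ or $A_k$. For $z$ in the domain of $P$, $b\in E$ with $|b|<1/\e$, and $y\in Q$, put
\[
\kappa_{P,\e}(b,z)=\Bigl(P(z)\bigl(\e b+\sqrt{1-\e^2\,b\cdot b}\;e\bigr),\ z\Bigr),
\qquad
\lambda_{P,\e}(y,z)=\bigl(\e^{-1}\pi(P(z)^{-1}y),\ z\bigr).
\]
Then $\lambda_{P,\e}\kappa_{P,\e}$ is the identity. The map $\kappa_{P,\e}$ is an open embedding into $Y$, and its image consists of those $(y,z)$ for which $P(z)^{-1}y$ lies in the open set
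\[
Q_+=\{y\in Q:|\pi(y)|<1,\ \re(y\cdot e)>0\}.
\]
Note that $\lambda_{A_k,\e}$ is holomorphic on all of $Y$.

\begin{lemma}\label{lem-equivariant}
The open embedding $\Phi=\kappa_{A,\e}\circ\Theta_\delta$ is $K$--equivariant on every invariant subset of its domain, and $\Phi(q,0)=(f(q),q)$.
\end{lemma}

\begin{proof}
Since $A(z)$ is orthogonal and $A(z)e=f(q)$, the map $A$ cancels from the composite:
\[
\Phi(q,v)=\Bigl(\e a+\sqrt{1-\e^2\,a\cdot a}\;f(q),\ \sqrt{1+\delta s}\;q\Bigr).
\]
Here $s$ is invariant, while $a$ and $f(q)$ are equivariant.
\end{proof}

The telescope will be formed from maps $\Phi$ of this kind. Replacing $A$ by $A_k$ destroys equivariance, but it produces large balls that contain the image of $\Phi$.

\begin{definition}
A \emph{coordinate ball of radius $r$} is a holomorphic map $\chi\colon B(r+2)\to Y$ with relatively compact image, for which there is a holomorphic map $\lambda\colon Y\to\bbC^N$ with $\lambda\chi=\mathrm{id}$.
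\end{definition}

A coordinate ball is an open embedding. For small $\e$ the restriction of $\kappa_{A_1,\e}$ to $B(3)$ is a coordinate ball of radius one.

\begin{lemma}\label{lem-step}
Let $\chi$ be a coordinate ball of radius $r$ with image in $L=L(R)$, and let $\eta>0$. Then there are $\delta,\e>0$ such that $\Phi=\kappa_{A,\e}\Theta_\delta$ is defined on $L$, and there is a coordinate ball $\chi'$ of radius $r'\ge r+1$, such that
\begin{enumerate}
\item $\Phi(L)\subset\chi'(B(r'))$;
\item $|\chi'^{-1}\Phi\chi(w)-w|<\eta$ for $|w|\le r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose in order $\delta$, an automorphism $\alpha$, $r'$, $\e$ and an index $k$.

Take $\delta$ so small that $L\subset D_\delta$, and write $\Theta=\Theta_\delta$. The map $g=\Theta\chi\colon B(r+2)\to\bbC^N$ is injective, and we claim that its image $\Omega$ is Runge. If $\varphi$ is holomorphic on $\Omega$, then $\varphi g$ is a locally uniform limit of polynomials $\varphi_l$. Let $\lambda$ be a holomorphic left inverse of $\chi$ defined on $Y$. The functions $\varphi_l\lambda\Theta^{-1}$ are holomorphic on $E\times U$ and converge to $\varphi$ on $\Omega$. As $E\times U$ is Runge, each of them is a limit of polynomials. This proves the claim.

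By Theorem~\ref{thm-AL}, $g$ is a locally uniform limit of automorphisms of $\bbC^N$. Since $g$ is injective, their inverses converge to $g^{-1}$ locally uniformly on $\Omega$. So there is an automorphism $\alpha$ with
\begin{equation}\label{eq-close}
|\alpha^{-1}\Theta\chi(w)-w|<\eta\qquad\text{for }|w|\le r+1 .
\end{equation}
Choose $r'\ge r+1$ with
\begin{equation}\label{eq-inside}
\alpha^{-1}\Theta(L)\subset B(r').
\end{equation}
Then choose $\e$ so small that $|b|<1/\e$ at all points $(b,z)$ of the compact set $\alpha(\overline{B(r'+2)})$. This set contains $\Theta(L)$, so $\Phi$ is defined on $L$. For every $k$ the map
\[
\chi_k'=\kappa_{A_k,\e}\circ\alpha\colon B(r'+2)\to Y
\]
is a coordinate ball of radius $r'$, with left inverse $\alpha^{-1}\lambda_{A_k,\e}$.

Finally let $k\to\infty$, keeping everything else fixed. For $(y,z)$ in the compact set $\Phi(L)$ we have $z\in U$ and $A(z)^{-1}y\in Q_+$. Hence for large $k$ we also have $A_k(z)^{-1}y\in Q_+$, and $\Phi(L)$ lies in the image of $\kappa_{A_k,\e}$. Moreover
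\[
\alpha^{-1}\lambda_{A_k,\e}\Phi\longrightarrow\alpha^{-1}\lambda_{A,\e}\Phi=\alpha^{-1}\Theta
\]
uniformly on $L$. Conditions \eqref{eq-close} and \eqref{eq-inside} are open conditions on compact sets, so for large $k$ they hold with $\alpha^{-1}\lambda_{A_k,\e}\Phi$ in place of $\alpha^{-1}\Theta$. They then give (2) and (1) for $\chi'=\chi'_k$.
\end{proof}

\begin{lemma}\label{lem-limit}
Let $r_j\to\infty$, and let $h_j\colon B(r_j+1)\to B(r_{j+1})$, $j\ge1$, be holomorphic maps with $|h_j(w)-w|\le2^{-j-1}$ for all $w$. Then each $h_j$ is an open embedding on $B(r_j)$, and the direct limit of
\[
B(r_1)\xrightarrow{\ h_1\ }B(r_2)\xrightarrow{\ h_2\ }\cdots
\]
is biholomorphic to $\bbC^N$.
\end{lemma}

\begin{proof}
By the Cauchy estimates $\|Dh_j-I\|\le2^{-j-1}$ on $B(r_j)$. As balls are convex,
\[
|h_j(w)-h_j(w')|\ge(1-2^{-j-1})\,|w-w'|
\]
there. The composites $h_l\circ\dots\circ h_j$ converge uniformly on $B(r_j)$, as $l\to\infty$, to a holomorphic map $H_j$. It satisfies
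\[
|H_j(w)-w|\le\tfrac12,\qquad |H_j(w)-H_j(w')|\ge\tfrac12|w-w'|,\qquad H_{j+1}h_j=H_j .
\]
Thus the $H_j$ define an injective holomorphic map from the direct limit to $\bbC^N$.

If $|c|<r_j-1$, then $w\mapsto w-H_j(w)+c$ maps the closed ball of radius $\frac12$ about $c$ into itself. A fixed point of this map solves $H_j(w)=c$. So the map from the direct limit is also surjective.
\end{proof}

We can now prove Theorem~\ref{thm-main} in a more precise form.

\begin{theorem}\label{thm-telescope}
Let $d=\dim V\ge2$ and let $f_0\colon S(V)\to S(V)$ be a $K$--map of degree zero. There is a continuous action of $K$ on $M=\bbC^{2d-1}$ by holomorphic automorphisms such that, for every closed subgroup $H$, the homology of $M^H$ is the direct limit of
\[
H_*(S(V^H))\xrightarrow{\ f_0\ }H_*(S(V^H))\xrightarrow{\ f_0\ }\cdots .
\]
In particular $M^H\ne\emptyset$ if and only if $V^H\ne0$. The action is effective if $V$ is faithful.
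\end{theorem}

\begin{proof}
Start with a coordinate ball $\chi_1$ of radius $r_1=1$. Given $\chi_j$, of radius $r_j$, choose $R_j$ so that the interior $M_j$ of $L(R_j)$ contains its image. Lemma~\ref{lem-step} with $\eta=2^{-j-1}$ gives $\Phi_j$ and $\chi_{j+1}$.

By Lemma~\ref{lem-equivariant} the maps $\Phi_j\colon M_j\to M_{j+1}$ are equivariant open holomorphic embeddings. Their direct limit $M$ is therefore a complex manifold on which $K$ acts continuously by holomorphic automorphisms. The action is effective if it is effective on $M_1$, which is the case when $V$ is faithful.

Each $\Phi_j$ factors through a ball, giving a sequence of open embeddings
\[
B(r_1)\xrightarrow{\ \chi_1\ }M_1\xrightarrow{\ \chi_2^{-1}\Phi_1\ }B(r_2)\xrightarrow{\ \chi_2\ }M_2\xrightarrow{\ \chi_3^{-1}\Phi_2\ }B(r_3)\longrightarrow\cdots .
\]
So $M$ is also the direct limit of the balls $B(r_j)$ under the maps $h_j=\chi_{j+1}^{-1}\Phi_j\chi_j$. These satisfy the hypotheses of Lemma~\ref{lem-limit}, and hence $M\cong\bbC^N$.

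The fixed set $M^H$ is the increasing union of the open subsets $M_j^H$. Each $M_j$ deformation retracts equivariantly onto $S(V)$. Since $\Phi_j(q,0)=(f(q),q)$, the map $\Phi_j$ corresponds to $f_0$ under these retractions. The statement about homology follows.
\end{proof}

\section{Actions on Complex Euclidean Space}

We now apply Theorem~\ref{thm-telescope} to the spheres of Section 2.

\begin{proof}[Proof of Theorem~\ref{thm-cyclic}]
Write $m=ab$ with $a,b>1$ relatively prime. Let a generator of $\bbZ/m$ act on $V_1=\bbC$ by $e^{2\pi i/a}$ and on $V_2=\bbC$ by $e^{2\pi i/b}$. The isotropy subgroups on the circles $S(V_1)$ and $S(V_2)$ have indices $a$ and $b$, and they fix $V_1$ and $V_2$ respectively. By Proposition~\ref{prop-join} the join $S(V_1\oplus V_2)$ is compressible.

The representation $V_1\oplus V_2$ is faithful, has real dimension $4$, and has no nonzero fixed vector. Theorem~\ref{thm-telescope} gives an effective action of $\bbZ/m$ on $\bbC^7$ without fixed points, and a generator is the required automorphism.
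\end{proof}

To pass from compact to reductive groups we use the following fact: a continuous action of a compact Lie group $K$ on $\bbC^n$ by holomorphic automorphisms extends to a holomorphic action of $K^{\bbC}$ (see \cite{Ku1}). It rests on the theorem of \cite{F1} that a holomorphic vector field on $\bbC^n$ which is complete in real time is complete in complex time.

\begin{proof}[Proof of Theorem~\ref{thm-reductive}]
Write $G=K^{\bbC}$ with $K$ compact. The condition on $G$ says that $K$ is $p$--toral for some $p$. If it fails, then Proposition~\ref{prop-exist} and Theorem~\ref{thm-telescope} give an action of $K$ on some $\bbC^n$ without fixed points, and this action extends to $G$.

The converse is classical. Let $K$ be $p$--toral and let $G$ act on $\bbC^n$. By Smith theory (see \cite{Br}, Chapter III), the fixed set of the subgroup $\{t\in T:t^{p^k}=1\}$ is a nonempty mod $p$ acyclic submanifold. These connected closed submanifolds decrease with $k$, so they stabilize. The subgroups have dense union in $T$, so the limit is the fixed set of $T$. The $p$--group $K/T$ has a fixed point on this mod $p$ acyclic manifold. The stabilizer of that point in $G$ is a closed complex subgroup containing $K$, and so it is $G$.
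\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-isotropy}]
Let $G$ be finite. For each subgroup $H$ whose order is not a prime power, choose a holomorphic action of $H$ without fixed points on a Euclidean space $M_H$. The space of $H$--maps $G\to M_H$ is a product of $[G:H]$ copies of $M_H$, and $G$ acts on it holomorphically. Evaluation at $1$ is an $H$--map to $M_H$, so $H$ has no fixed point in this space. The product of these spaces over all such $H$ has the required property.
\end{proof}

\begin{example}
Conner and Montgomery \cite{CM} use an $SO(3)$--map of degree zero on the unit sphere of the irreducible representation of dimension five. It follows that $PSL_2(\bbC)=SO(3)^{\bbC}$ acts holomorphically on $\bbC^9$ without fixed points.
\end{example}

The method also gives new actions of groups for which fixed points must exist.

\begin{example}
Let $\bbZ/p$, $p$ a prime, act on $V=\bbR^2\oplus\bbC$, trivially on $\bbR^2$ and by $e^{2\pi i/p}$ on $\bbC$. The join of a map of degree $p$ on $S(\bbR^2)$ with the identity of $S(\bbC)$ is equivariant and has degree $p$. Applying Lemma~\ref{lem-degree} at a free orbit, we reduce the degree to zero without changing the map on the fixed circle.

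We obtain a holomorphic action of $\bbZ/p$ on $\bbC^7$ whose fixed set $F$ has $H_1(F)\cong\bbZ[1/p]$. This action is not conjugate to a linear one even by a homeomorphism, and the same is true of its product with any representation.
\end{example}

\begin{remark}
An automorphism $g\neq 1$ of $\bbC^2$ of finite order has a fixed point. Indeed, a power of $g$ has prime order, its fixed set is a point, a disc or a copy of $\bbC$, and $g$ fixes a point of this set. The least dimension in which Theorem~\ref{thm-cyclic} can hold thus lies between $3$ and $7$; we have not determined it. Our actions arise from a limiting process, and they do not decide the fixed point problem for algebraic actions of reductive groups \cite{Kr}.
\end{remark}

\section{Free Actions and Periodic Isotropy}

In this section all groups are finite unless stated otherwise. The following lemma is a linear version of Lemma 2.8 of \cite{AS}, with direct sums in the role of fiber joins. Related arguments for extending equivariant bundles appear in \cite{CP}, \cite{LO} and \cite{UY}.

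\begin{lemma}\label{lem-multiples}
Let $\Lambda\neq 0$ be a complex representation of a finite group $H$, and let $k\ge0$. There is an integer $l_0>0$ with the following property. If $l$ is a positive multiple of $l_0$, $r=l\dim\Lambda$, and $P$ is a free $H$--CW complex of dimension at most $k$, then there is a map
\[
u\colon P\to\mathrm{Iso}(\bbC^r,\Lambda^l),\qquad u(hx)=h\circ u(x)\quad(h\in H),
\]
which is null--homotopic when the group is forgotten.
\end{lemma}

\begin{proof}
Let $S$ be the $(k+1)$--skeleton of a model for $EH$ with finitely many cells in each dimension. The bundle $(S\times\Lambda)/H$ over the finite complex $S/H$ is pulled back from $BH$, so its rational Chern classes vanish in positive degrees. Its class in reduced $K$--theory therefore has finite order. Choose a multiple $l_0>k+1$ of this order.

For $l$ a multiple of $l_0$, the bundle $(S\times\Lambda^l)/H$ is stably trivial and its rank exceeds the dimension of the base, so it is trivial. A trivialization is the same as an equivariant map $S\to\mathrm{Iso}(\bbC^r,\Lambda^l)$. Compose it with an $H$--map $P\to S$. Such a map exists and is null--homotopic, because $S$ is $k$--connected.
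\end{proof}

\begin{proposition}\label{prop-bundle}
Let $G$ act effectively and holomorphically on a connected Stein manifold $Z$. Suppose that every nontrivial isotropy subgroup contains exactly one subgroup of prime order. Then there is a holomorphic $G$--vector bundle $\xi$ over $Z$, of positive rank, such that $G$ acts freely on the complement of the zero section and $\xi$ is holomorphically trivial when the group is forgotten.
\end{proposition}

\begin{proof}
As $C$ ranges over the subgroups of prime order, the fixed sets $Z^C$ are pairwise disjoint closed submanifolds. Choose disjoint closed tubular neighborhoods $\mathcal N_C$ of them with $g\mathcal N_C=\mathcal N_{gCg^{-1}}$. Let $Z_0$ be the complement of the union of their interiors; $G$ acts freely on $Z_0$.

Take one $C$ from each conjugacy class, and let $H$ be its normalizer. Let $\Lambda_C$ be the representation of $H$ induced from a nontrivial character of $C$. Since $C$ is normal in $H$, it fixes no nonzero vector of $\Lambda_C$. Every nontrivial subgroup of $H$ which fixes a point of $\mathcal N_C$ contains $C$. Hence $H$ acts freely on $\mathcal N_C\times(\Lambda_C^l\setminus0)$ for all $l>0$.

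Apply Lemma~\ref{lem-multiples} to the free $H$--manifold $\partial\mathcal N_C$, choosing the integers $l_C$ so that $r=l_C\dim\Lambda_C$ is independent of $C$. The resulting maps $u$ glue the bundles $G\times_H(\mathcal N_C\times\Lambda_C^{l_C})$ to the bundle $Z_0\times\bbC^r$, on whose fiber $G$ acts trivially. This gives a topological $G$--vector bundle $\xi_0$ on which $G$ acts freely away from the zero section. The gluing maps are null--homotopic, so $\xi_0$ is trivial when the group is forgotten.

Let $t\colon\xi_0\to\bbC^r$ be a trivialization, and let $\Pi$ be the representation of $G$ on the functions $G\to\bbC^r$. Sending a vector $w$ to the function $g\mapsto t(g^{-1}w)$ embeds $\xi_0$ equivariantly in $Z\times\Pi$. So $\xi_0$ is classified by a $G$--map from $Z$ to the Grassmannian of $r$--planes in $\Pi$. By Theorem~\ref{thm-equiv-oka} this map is $G$--homotopic to a holomorphic one, which classifies a holomorphic $G$--bundle $\xi$ topologically $G$--isomorphic to $\xi_0$. By Theorem~\ref{thm-grauert}, applied to its frame bundle, $\xi$ is holomorphically trivial.
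\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-free}]
Let $G$ act on $\bbC^n$ as in Corollary~\ref{cor-isotropy}. After multiplying by a faithful representation we may assume that this action is effective. The isotropy subgroups of $Z=X\times\bbC^n$ are $p$--groups with periodic cohomology. They are therefore cyclic or generalized quaternion (\cite{CE}, XII.11), and each nontrivial one has a unique subgroup of prime order.

The proof of Proposition~\ref{prop-bundle} uses connectedness only to ensure that no $Z^C$ contains a component of $Z$, and here this is guaranteed by the second factor. We obtain a bundle $\xi$ over $Z$, of rank $r$ say. The group acts freely and holomorphically on
\[
\{(w,\omega)\in\xi\oplus\xi^*:\omega(w)=1\},
\]
since $w\ne0$ at each of its points. A holomorphic trivialization of $\xi$ identifies this manifold, over $Z$, with
\[
Z\times\Bigl\{(w,\omega)\in\bbC^{2r}:\sum w_i\omega_i=1\Bigr\}\cong X\times\bbC^n\times Q^{2r-1}.\qedhere
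\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-free}]
If $G$ has periodic cohomology, take $X$ to be a point in Theorem~\ref{thm-free}. Conversely, $\bbC^n\times Q^m$ is a finite dimensional complex homotopy equivalent to $\bbS^m$, and a finite group acting freely on such a complex has periodic cohomology (see \cite{AS}).
\end{proof}

For instance, the symmetric group $\Sigma_3$ acts freely and holomorphically on some $\bbC^n\times Q^m$, although by a theorem of Milnor \cite{Mi} it acts freely on no sphere. We close with two further applications of Theorem~\ref{thm-free}.

\begin{example}
By \cite{AS}, each of the simple groups $A_5$, $SL_3(\mathbb F_2)$, $U_3(3)$ and $U_3(4)$ acts on a linear sphere $\bbS^k$ with periodic isotropy. The complexified action on $Q^k$ also has periodic isotropy, since $Q^k$ retracts equivariantly onto $\bbS^k$. Hence each of these groups acts freely and holomorphically on some $Q^k\times Q^m\times\bbC^n$.
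\end{example}

\begin{example}
Let $\Gamma$ be a crystallographic group with translation lattice $\bbZ^k$, and suppose that its finite subgroups have periodic cohomology. The finite group $\Gamma/\bbZ^k$ acts on the Stein manifold $X=\bbC^k/\bbZ^k\cong(\bbC^*)^k$, with isotropy subgroups isomorphic to finite subgroups of $\Gamma$. Apply Theorem~\ref{thm-free} and pull back along $\bbC^k\to X$. We find that $\Gamma$ acts freely, properly and holomorphically on some $\bbC^{k+n}\times Q^m$.
\end{example}

\end{document}
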